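\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Oscillatory orbits have measure zero for generic laws of attraction in the restricted three body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An orbit of the three body problem is oscillatory if it is unbounded but does not tend to infinity. Kolmogorov and Alekseev conjectured that such orbits form a set of measure zero.

We prove this statement for a generic law of attraction close to Newton's, in the Sitnikov problem and in the restricted planar circular problem with large Jacobi constant. For Newton's law itself we prove that the oscillatory orbits are nowhere dense, and that almost all of them have zero Lyapunov exponents.
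\end{abstract}

\tableofcontents

\section{Introduction}

In a restricted three body problem, a massless body at position $q$ is attracted by two primaries of masses $m_1+m_2=1$ whose motion is $2\pi$-periodic. We allow the law of attraction to vary, so the Hamiltonian is
\[
H(q,p,t)=\frac{|p|^2}{2}+\sum_{i=1,2}m_i\Big(-\frac1{d_i}+v(d_i)\Big),
\]
where $d_i$ is the distance to the $i$-th primary. Newton's law is $v=0$. We only use functions $v$ that vanish on $[0,2]$, so the primaries keep their Keplerian motion. We study two classical models.
\begin{itemize}
\item[(S)] \emph{The Sitnikov problem.} Here $q\in\RR$ and $d_1=d_2=\sqrt{q^2+\ell(t)^2}$, where $\ell=\frac12(1-e_0\cos\xi)$, $t=\xi-e_0\sin\xi$ and $e_0\in(0,1)$.
\item[(C)] \emph{The planar circular problem.} Here $q\in\mathbb C$, and the primaries have masses $1-\mu$, $\mu$ and positions $-\mu e^{it}$, $(1-\mu)e^{it}$, with $\mu\in(0,1/2]$. We fix the Jacobi integral $H-G=-J$, where $G$ is the angular momentum, and pass to the rotating frame.
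\end{itemize}
In both cases we get a flow on a three dimensional manifold $\MM$ that preserves the Liouville measure. Our purpose is to bound from above the size of the set of its oscillatory orbits.

\subsection{Final motions and their measure}

Put $r=|q|$. In the classification of Chazy (see \cite{AKN}), an orbit defined for all $t\geq0$ is
\begin{itemize}
\item hyperbolic ($H^+$) if $r\to\infty$ and $\dot r$ has a positive limit,
\item parabolic ($P^+$) if $r\to\infty$ and $\dot r\to0$,
\item bounded ($B^+$) if $\limsup r<\infty$,
\item oscillatory ($OS^+$) if $\limsup r=\infty$ and $\liminf r<\infty$.
\end{itemize}
The superscript $-$ refers to the past.

The existence of oscillatory orbits is now well understood. They were found in (S) by Sitnikov \cite{Si}, and explained through symbolic dynamics by Alekseev \cite{Al} and Moser \cite{Mo}. In (C) they were obtained by Llibre and Sim\'o \cite{LS} for small $\mu$, and by Guardia, Mart\'in and Seara \cite{GMS} for every $\mu$. Guardia, Mart\'in, Sabbagh and Seara \cite{GMSS} treated the elliptic problem with small eccentricity. The planar problem with three positive masses is treated in \cite{GMPS,GP}.

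Their measure is not known. It is the only entry left open in Alekseev's table of final motions \cite{Al}. Alekseev conjectured that it is zero and attributed the conjecture to Kolmogorov. Arnold regarded the question as the central one of celestial mechanics, see \cite{GK,GMSS}.

The closest earlier work is that of Gorodetski and Kaloshin \cite{GK}. They prove that in (S) and (C) the oscillatory set has full Hausdorff dimension for generic parameters in suitable open sets. Garrido, Mart\'in and Paradela \cite{GMP} obtain related results, together with unbounded families of elliptic islands. These are lower bounds on the size of the oscillatory set. They also show that the dynamics near it is far from uniformly hyperbolic. We know of no upper bound in these models beyond the classical consequences of the recurrence theorem.

\subsection{Main results}

We use two spaces of functions vanishing on $[0,2]$. Each is complete for the weighted supremum norms that its definition suggests.
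\begin{itemize}
\item $\VV^6$ consists of the $C^6$ functions with $v=o(r^{-4/3})$, $v'=o(r^{-25/12})$ and $v^{(j)}=o(1)$ for $2\le j\le6$, as $r\to\infty$.
\item $\VV^\infty$ consists of the $C^\infty$ functions with $v^{(j)}=o(r^{-4/3-3j/4})$ for all $j\ge0$.
\end{itemize}
In both, the extra force decays faster than Newton's, and the compactly supported functions are dense.

We need one hypothesis on the Newtonian problem.
\begin{itemize}
\item[(H)] For $v=0$ there is an orbit in $P^-\cap H^+$.
\end{itemize}
It holds whenever the invariant manifolds of infinity cross. This is known in (S) for all $e_0$ outside a discrete set \cite[Ch.~III]{Mo}. It is known in (C) for every $\mu\in(0,1/2]$ and all $J\geq J_0(\mu)$ \cite{GMS}.

\begin{theorem}\label{thm:A}
Consider (S), or (C) with $\mu\neq1/2$, and assume (H). For every $v$ in a residual subset of a neighborhood of $0$ in $\VV^6$, the oscillatory orbits have measure zero in $\MM$.
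\end{theorem}

For small mass ratio the same holds in the smooth category.

\begin{theorem}\label{thm:B}
Consider (C) with $J$ large enough and $0<\mu<\mu_0(J)$. For every $v$ in a residual subset of a neighborhood of $0$ in $\VV^\infty$, the oscillatory orbits have measure zero in $\MM$.
\end{theorem}

The third result is about Newton's law. It proves the topological form of the conjecture, and it rules out a chaotic component of positive measure made of oscillatory orbits.

\begin{theorem}\label{thm:C}
Let $v=0$. Consider (S) under hypothesis (H), or (C) with any $\mu\in(0,1/2]$ and $J$ large enough.
\begin{enumerate}
\item Every oscillatory orbit is a limit of hyperbolic ones. In particular $OS^+$ is nowhere dense in $\MM$.
\item Almost every oscillatory orbit has zero Lyapunov exponents, with respect to physical time.
\end{enumerate}
\end{theorem}

We do not prove that $v=0$ belongs to the residual sets above, so the conjecture for Newton's law remains open. The residual sets depend on $e_0$, or on $(\mu,J)$. The theorems are not vacuous: a crossing of the manifolds of infinity survives small perturbations, and then the nested interval argument of \cite{Si} produces oscillatory orbits.

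\subsection{Gaps near infinity}

After a long excursion, the fate of the body depends on the phase of the primaries at its return. For an arc of phases it is ejected. Changing $v$ far away changes the duration of the excursion. This suggests a proof: choose $v$ at random, so that an orbit which goes farther than ever before returns at a random phase.

This argument fails. An oscillatory orbit may beat its record by arbitrarily small amounts. It then meets a smooth perturbation gradually, and the new phase is never independent of the past.

We remove this obstacle by creating a \emph{gap}. This is an interval of distances such that every orbit with an apocenter in it is hyperbolic in the past or in the future. Almost every oscillatory orbit must jump over a gap, so a perturbation that starts inside the gap meets it all at once. Gaps can be created as soon as the ejecting arc has length at least $\pi$. We call such a law \emph{wide}. We show that wide laws are dense near $0$ in $\VV^6$. In the setting of Theorem \ref{thm:B}, Newton's law is itself wide.

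Section \ref{sec:exc} describes the excursions near infinity. Section \ref{sec:gap} shows that density of wide laws implies the generic statement. Section \ref{sec:wide} constructs wide laws and proves Theorems \ref{thm:A} and \ref{thm:B}. Theorem \ref{thm:C} is proved in Section \ref{sec:newton}. A Melnikov computation is deferred to Appendix \ref{app}.

\section{Excursions near infinity}\label{sec:exc}

Let $\VV$ be either of the two spaces. All laws are taken in a small neighborhood of $0$. In (C) put $\theta=t-\arg q$. In (S) put $\theta=t$ and $G=J=0$, and identify states related by $q\mapsto-q$. Both systems are reversible under $(r,\theta,\dot r)\mapsto(r,-\theta,-\dot r)$.

For large $r$ the force is at most $2/r^2$. Comparison with rectilinear motion then gives, for $r$ larger than an absolute constant,
\begin{equation}\label{eq:escape}
\dot r\ge0,\quad |\dot q|^2\geq100/r\quad\Longrightarrow\quad\text{the orbit is in }H^+ .
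\end{equation}
Every hyperbolic orbit eventually satisfies these inequalities strictly. Hence \emph{belonging to $H^+$ is an open condition on the initial state and on $v$}.

Fix a large $r_*$. We call $\{r\ge r_*,\ |\dot q|^2\le100/r\}$ the \emph{far region}. In it
\[
G=J+\OO(r^{-1}),\qquad \dot\theta=1+\OO(r^{-2}),\qquad \ddot r=-r^{-2}(1+o(1)).
\]
So an outgoing orbit in the far region is hyperbolic, or parabolic, or it reaches a nondegenerate maximum of $r$ and falls back to $r=r_*$. We call such a maximum an \emph{apocenter}, and write $R_a$, $\theta_a$ for the values of $r$, $\theta$ there.

The next lemma is classical and goes back to Schwarzschild (see \cite{AKN}).

\begin{lemma}\label{lem:schw}
Almost no orbit in $H^-$ has $\liminf_{t\to+\infty}r<\infty$.
\end{lemma}

\begin{proof}
Such an orbit visits a set of finite measure $\{r\le C\}$ (with $|\dot q|\le C$ in (S)) at arbitrarily large positive times. By the recurrence theorem, almost every orbit that does so also visits this set at arbitrarily large negative times.
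\end{proof}

\subsection{The phase of a parabolic orbit}

Define
\[
u_0(r)=-\frac1r+\frac{J^2}{2r^2},\qquad \tau(r)=\int_{r_*}^r\frac{dr'}{\sqrt{-2u_0(r')}},\qquad h=\frac{\dot r^2}2+u_0(r).
\]
Along an incoming orbit in the far region, with $r|h|$ small, the angle $\phi=\theta+\tau(r)$ satisfies
\begin{equation}\label{eq:phi}
\frac{d\phi}{dr}=\tau'(r)^3\,h\,\big(1+\OO(rh)\big)+\OO(r^{-3/2}),\qquad \tau'\sim\sqrt{r/2}.
\end{equation}
Suppose that $v$ has compact support. Beyond the support, $dh/dr=\OO(r^{-4})$. On an orbit in $P^-$ we therefore have $h=\OO(r^{-3})$, and $\phi$ converges as $t\to-\infty$ with error $\OO(r^{-1/2})$. We call the limit the \emph{phase} of the orbit.

A closed arc $I\subset\RR/2\pi\mathbb Z$ of positive length is an \emph{exit arc} if every orbit in $P^-$ with phase in $I$ belongs to $H^+$. A compactly supported law is \emph{wide} if it has an exit arc of length $\pi$.

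\begin{lemma}\label{lem:exit}
If $v$ has compact support, an orbit in $P^-$ is determined by its phase. Under (H), every compactly supported $v$ close enough to $0$ has an exit arc.
\end{lemma}

\begin{proof}
Use $r$ as independent variable beyond the support. The derivatives of $dh/dr$ with respect to $\phi$ and $h$ are $\OO(r^{-4})$ and $\OO(r^{-3})$. Those of $d\phi/dr$ are $\OO(r^{-4})$ and $\OO(r^{3/2})$. For two orbits with the same phase, let $\Delta(r)$ be the supremum of the difference of their angles $\phi$ over $[r,\infty)$. Integrating from infinity, their values of $h$ differ by $\OO(r^{-3}\Delta(r))$. Hence $\Delta(r)\le Cr^{-1/2}\Delta(r)$, and the orbits coincide.

The orbits in $P^-$ first cross a large radius in a compact set, on which the phase is continuous and injective. So the phases of those that are not in $H^+$ form a closed set. It remains to find one orbit in $P^-\cap H^+$.

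For $v=0$, the first crossings of $r=r_*$ by orbits in $P^-$ form the graph of a function $\dot r=\Gamma(\theta)$ \cite{McG,Mo,LS}. By (H), some point $(\theta_0,\Gamma(\theta_0))$ lies in $H^+$. For small $v$, consider the segment $r=r_*$, $\theta=\theta_0$, $-\sqrt{101/r_*}\le\dot r\le0$. Followed backwards, one end is at an apocenter and the other escapes hyperbolically without turning. These two behaviors are open, so some point of the segment has a monotone parabolic past. As $v\to0$, every such point tends to $(\theta_0,\Gamma(\theta_0))$. It is therefore in $H^+$ for small $v$.
\end{proof}

\subsection{Perturbations far from the primaries}

Fix a compactly supported law $v_0$, and enlarge $r_*$ so that $v_0$ is not felt in the far region. A sequence $v_n=v_0+P_n+Z_n$ tending to $v_0$ in $\VV$ is \emph{admissible} if $P_n$, $Z_n$ have compact support and
\[
\sup_r r^{4/3+3j/4}|P_n^{(j)}|\to0\quad(0\le j\le3),\qquad \sup_r r^4|Z_n'|\to0 .
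\]
Put $u_n=u_0+P_n$ and $c=1/12$. In (C) we have $d_i=r+\sigma_i\cos\theta+\OO(1/r)$, where $\sigma_1=\mu$ and $\sigma_2=\mu-1$, so that $\sum m_i\sigma_i=0$. In (S) we have $d_i=r+\OO(1/r)$. In both cases the radial force due to $P_n$ is $-P_n'(r)$, up to terms of the size of $P_n'''$, $P_n''/r$ and $P_n'/r^2$. Thus, in the far region,
\begin{equation}\label{eq:radial}
\ddot r=-u_n'(r)+b,\qquad |b|\le Cr^{-7/2-c}.
\end{equation}
It follows that on a monotone arc contained in $r\ge\bar r$,
\begin{equation}\label{eq:energy}
\tfrac12\dot r^2+u_n(r)\ \text{ varies by }\ \OO(\bar r^{-5/2-c}).
\end{equation}

Consider an excursion with apocenter $(R_a,\theta_a)$, and put $E=u_n(R_a)$. Since $u_n'\asymp r^{-2}$, equation \eqref{eq:radial} gives
\[
\tfrac12\dot r^2=\int_r^{R_a}(u_n'-b)=(E-u_n(r))\big(1+\OO(r^{-3/2-c})\big).
\]
Moreover $\int_{\bar r}^{R_a}r^{-3/2-c}(1/r-1/R_a)^{-1/2}dr\le C\bar r^{-c}$, uniformly in $R_a$. Define the fall time
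\[
T_n(E)=\int_{r_*}^{u_n^{-1}(E)}\frac{dr}{\sqrt{2(E-u_n(r))}} .
\]
We conclude that, when the orbit crosses $r=\bar r$ after ($+$) or before ($-$) the apocenter,
\begin{equation}\label{eq:fall}
\theta\pm\tau(\bar r)=\theta_a\pm T_n(E)+\OO\Big(\bar r^{-c}+\Big|\tau(\bar r)-\int_{r_*}^{\bar r}\frac{dr}{\sqrt{2(E-u_n)}}\Big|\Big).
\end{equation}
The last term tends to zero if $\bar r$ is fixed, $n\to\infty$ and $E\to0$. It is $\OO(|E|\bar r^{5/2})$ if $P_n$ vanishes on $[r_*,\bar r]$ and $|E|\bar r$ is small.

\begin{lemma}\label{lem:robust}
Let $I$ be an exit arc of $v_0$, let $v_n$ be admissible, and let $R_n\to\infty$. For large $n$ the following hold.
\begin{enumerate}
\item[(a)] A translate of $I$ is an exit arc of $v_n$.
\item[(b)] Suppose that an orbit of $v_n$ has an apocenter with $R_a\ge R_n$, and put $E=u_n(R_a)$. If $T_n(E)+\theta_a\in I$, the orbit is in $H^+$. If $T_n(E)-\theta_a\in I$, it is in $H^-$.
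\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the first assertion of (b) fails along a subsequence. Take the states at which the offending orbits fall back to $r=r_*$. A subsequence converges to a state whose past under $v_0$ is monotone and stays in the far region, so it lies in $P^-$. Let $n\to\infty$ and then $\bar r\to\infty$ in \eqref{eq:fall}. We find that its phase belongs to $I$. So the limit is in $H^+$, which contradicts the openness of this condition. The second assertion follows by reversibility.

For (a), put $\tau_n=\int_{r_*}^r(-2u_n)^{-1/2}$. For large $r$, the difference $\tau_n-\tau$ is a constant $c_n$. On an orbit of $v_n$ in $P^-$, estimate \eqref{eq:energy} shows that $\theta+\tau_n(r)$ differs from its limit by $\OO(r^{-c})$, uniformly in $n$. The same compactness argument then shows that $I-c_n$ is an exit arc.
\end{proof}

\section{Ejection behind a gap}\label{sec:gap}

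\begin{proposition}\label{prop:generic}
Let $\UU_0$ be a small open neighborhood of $0$ in $\VV$ in which wide laws are dense. Then $OS^+$ has measure zero for every $v$ in a residual subset of $\UU_0$.
\end{proposition}

\begin{proof}
In (C), parametrize the part of $\MM$ over a distant annulus by the position and the direction of the velocity in the rotating frame. In these coordinates the Liouville measure is the Lebesgue measure, whatever $v$ is. In (S) use $(q,\dot q,t)$. Let $B$ be a compact box in these coordinates, and write $|\cdot|$ for the measure. Put
\[
k(v)=|B\setminus H^+_v|,\qquad \nu(v)=|B\cap OS^+_v| .
\]
Every oscillatory orbit passes through the interior of one of countably many such boxes. So it is enough to prove that $\{\nu\ge m\}$ is nowhere dense for each $m>0$.

Suppose that it is dense in an open set $\UU\subset\UU_0$. Let $k_*$ be the infimum of $k$ over the wide laws in $\UU$. Choose a wide $v_0\in\UU$ and a compact set $B_0\subset B\cap H^+_{v_0}$ such that
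\begin{equation}\label{eq:B0}
|B\setminus B_0|<k_*+m/6 .
\end{equation}
Let $I=[\phi_0,\phi_0+\pi]$ be an exit arc of $v_0$. We will construct a wide law in $\UU$ with $k<k_*$. The construction depends on a large number $R$, and $o(1)$ refers to $R\to\infty$. We put
\[
E_j=-2^{-j}/R,\qquad w=R^{-5/4}.
\]

\medskip\noindent\emph{Step 1. Prescribing the fall time.}
We use Abel's inversion formula, as in \cite[\S12]{LL}. Let $\rho_0(E)=|E|^{-1}+\OO(1)$ be the inverse function of $u_0$. The fall time of $u_0$ is $T_0(E)=\pi(-2E)^{-3/2}$ plus a function analytic at $0$.

Let $\sigma$ be smooth, with compact support in $(u_0(r_*),0)$ and $|\sigma'|\le\rho_0'/2$. Let $u$ be the inverse function of $\rho_0+\sigma$. Then $u-u_0$ has compact support, and the fall time of $u$ is
\[
T=T_0+\AAA\sigma',\qquad \AAA g(E)=\int_{-\infty}^E\frac{g(y)\,dy}{\sqrt{2(E-y)}} .
\]
This is linear in $\sigma$. The operator $\AAA$ commutes with differentiation, and $\AAA^2g=\frac\pi2\int_{-\infty}^E g$. Hence, if $\chi$ is a cutoff function equal to $1$ for $E\le E'$, then
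\begin{equation}\label{eq:abel}
\sigma=\tfrac2\pi\,\chi\,\AAA g\quad\text{gives}\quad \AAA\sigma'=g\ \text{ for } E\le E' .
\end{equation}

\medskip\noindent\emph{Step 2. The gap.}
Choose $g$ vanishing for $E\le E_0$ and such that
\[
T_0+g\ \text{ is a constant congruent to }\phi_0\text{ on }[E_0+w,E_0+6w].
\]
As $T_0'=\OO(R^{5/2})$, we can do this with $g^{(i)}=\OO(R^{5/4}w^{-i})$. Define $\sigma$ by \eqref{eq:abel}, with the cutoff placed between $E_0+7w$ and $E_0+8w$. Then $\sigma^{(i)}=\OO(R^{5/8}w^{-i})$, and in particular $\sigma'/\rho_0'=\OO(R^{-1/8})$.

The function $P=u-u_0$ is determined by $u=u_0(r-\sigma(u))$. It is supported where $r=R+\OO(R^{3/4})$, and it satisfies
\begin{equation}\label{eq:P}
|P^{(i)}(r)|\le C_i\,r^{-11/8-3i/4}.
\end{equation}
Since $11/8>4/3$, the laws $v_1=v_0+P$ are admissible as $R\to\infty$.

Put $R_y=(\rho_0+\sigma)(E_0+yw)$, so that $R_{y+1}-R_y\sim R^{3/4}$. For every $\theta_a$, one of the angles $\phi_0\pm\theta_a$ lies in $I$. By Lemma \ref{lem:robust}(b), for the law $v_1$ we get:
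\begin{equation}\label{eq:gap}
\text{every orbit with an apocenter in }[R_1,R_6]\text{ belongs to }H^+\cup H^- .
\end{equation}
These apocenters form a compact set. So \eqref{eq:gap} also holds for all laws close enough to $v_1$.

Choose such a law $v$ with $\nu(v)\ge m$. We take it so close to $v_1$ that \eqref{eq:energy} holds for it in $r\le R_7$. Let $\zeta$ be a cutoff function equal to $1$ on $[0,R_2+2]$ and to $0$ on $[R_3,\infty)$. We also require that $Z=\zeta\cdot(v-v_1)$ be within $1/R$ of $0$ in $\VV$, and that $\sup r^4|Z'|\le1/R$.

\medskip\noindent\emph{Step 3. Random delays behind the gap.}
Let $g_0$ be a smooth step that rises from $0$ to $1$ on $[E_0+4w,E_0+5w]$. For $j\ge1$, let $g_j$ be a smooth step that does so on $[E_j,E_{j+1}]$. Define $\sigma_j$ from $g_j$ by \eqref{eq:abel}, with the cutoff between $E_{j+4}$ and $E_{j+5}$.

Let $\omega=(\omega_0,\dots,\omega_n)$ be uniformly distributed in $[0,\pi]^{n+1}$. The number $n$ will be fixed below. Let $u_\omega$ and $T_\omega$ be the potential and the fall time associated with $\sigma+\sum_j\omega_j\sigma_j$, and put
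\[
v_\omega=v_0+(u_\omega-u_0)+Z .
\]
The supports of the $\sigma_j$ have bounded overlap. We have $\sigma_0^{(i)}=\OO(R^{-1/2}w^{-i})$, and $\sigma_j^{(i)}=\OO(|E_j|^{1/2-i})$ for $j\ge1$. So $u_\omega-u_0$ satisfies \eqref{eq:P}, uniformly in $n$ and $\omega$.

Any sequence of such laws with $R\to\infty$ is therefore admissible. Thus we can fix $R$ so large that, for all $n$ and $\omega$:
\begin{itemize}
\item $v_\omega$ belongs to $\UU$ and is wide, by Lemma \ref{lem:robust}(a);
\item Lemma \ref{lem:robust}(b) applies to $v_\omega$, for all apocenters beyond $R_1$;
\item the set $B_0$ is contained in $H^+$, both for $v$ and for $v_\omega$.
\end{itemize}
Note that $v_\omega$ and $v$ define the same equations in $r\le R_2$.

We also need the bound
\begin{equation}\label{eq:lip}
|T_\omega'(E)|\le C|E|^{-5/2}\qquad(E_0\le E<0).
\end{equation}
Indeed, $\AAA\sigma''=\OO(R^{5/8}w^{-3/2})=\OO(R^{5/2})$ and $\AAA\sigma_0''=\OO(R^{-1}w^{-2})=\OO(R^{3/2})$. For $j\ge1$, the function $\AAA\sigma_j''$ is $\OO(|E_j|^{-1})$ and vanishes for $E\le E_j$.

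\medskip\noindent\emph{Step 4. Ejection.}
Let $X$ be the set of points of $B$ that lie in $OS^+\setminus H^-$ for the law $v$. By Lemma \ref{lem:schw}, $|X|\ge m$. Fix $x\in X$, and follow its orbit until it first reaches $r=R_2$. Up to this time the orbit is the same for $v$ and for every $v_\omega$.

By \eqref{eq:gap}, under $v$ the orbit goes on beyond $R_6$. By \eqref{eq:energy}, the value $h_0$ of $\frac12\dot r^2+u_\omega(r)$ at this first crossing satisfies
\begin{equation}\label{eq:jump}
h_0\ge E_0+6w-o(w).
\end{equation}
This is the only place where the gap is used.

Now continue the orbit with the law $v_\omega$. If it leaves the far region on its way out, it is in $H^+$ by \eqref{eq:escape}. Otherwise, put $\varrho_0=R_2$ and $\varrho_j=0.9\cdot2^jR$ for $j\geq1$. Let $h_j$ be the value of $\frac12\dot r^2+u_\omega(r)$ when the orbit crosses $r=\varrho_j$. Up to that crossing the orbit depends only on $\omega_0,\dots,\omega_{j-1}$.

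We \emph{stop} at the first $j\le n$ with $h_j\le E_{j+3}$. If we do not stop at $j$, then \eqref{eq:energy} shows that the orbit reaches $\varrho_{j+1}$, with $h_{j+1}\ge E_{j+3}-o(|E_j|)$.

Suppose that we stop at $j$. Then the orbit has an apocenter, and $E=u_\omega(R_a)$ satisfies
\[
E=h_j+\OO(\varrho_j^{-5/2-c}).
\]
Both $E$ and $h_j$ lie in the interval where $g_j=1$ and the cutoff of $\sigma_j$ equals $1$. For $j=0$ this follows from \eqref{eq:jump}, and for $j\geq1$ from the preceding paragraph. Let $\omega'$ be $\omega$ with $\omega_j$ replaced by $0$. By \eqref{eq:lip} and \eqref{eq:abel},
\[
T_\omega(E)=T_\omega(h_j)+\OO(\varrho_j^{-c})=T_{\omega'}(h_j)+\omega_j+o(1).
\]
Apply \eqref{eq:fall} to the outgoing crossing of $\bar r=R^{1/5}$, which does not depend on $\omega$. It gives $\theta_a-T_\omega(E)=\psi(x)+o(1)$, with $\psi(x)$ independent of $\omega$. Therefore
\[
\theta_a+T_\omega(E)=\psi(x)+2T_{\omega'}(h_j)+2\omega_j+o(1).
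\]
The first two terms on the right do not depend on $\omega_j$, and neither does the event that we stop at $j$. The angle $2\omega_j$ is uniform on the circle. By Lemma \ref{lem:robust}(b), conditionally on stopping at $j$, the orbit is in $H^+$ with probability at least $\frac12-o(1)$. This estimate is uniform in $x$, $j$ and $n$.

It remains to consider the orbits that cross $r=\varrho_n$ inside the far region without having been stopped. The flow preserves an area form on the sections $\{r=\mathrm{const}\}$, which is comparable to $|\dot r\,d\dot r\wedge d\theta|$. So their first crossings of $r=R_2$ lie in a set of area $\OO(1/\varrho_n)$. The map sending $x\in X$ to its first crossing does not depend on $\omega$, and preimages of null sets under it are null. By absolute continuity we can fix $n$ so large that, for every $\omega$, these points $x$ have measure at most $m/10$.

\medskip\noindent\emph{Step 5. Conclusion.}
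By Fubini's theorem, for some $\omega$ we have
\[
|X\cap H^+_{v_\omega}|\ge\big(\tfrac12-o(1)\big)\tfrac9{10}m\ge m/3 .
\]
The set $X$ is disjoint from $B_0$, and $B_0\subset H^+_{v_\omega}$. By \eqref{eq:B0}, we get $k(v_\omega)\le|B\setminus B_0|-m/3<k_*$. Since $v_\omega$ is a wide law in $\UU$, this is a contradiction.
\end{proof}

\section{Wide laws: proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:wide}

\subsection{Focusing the incoming phases}

We enlarge an exit arc with a weak perturbation that resonates with the incoming parabolic orbits. It makes their phases obey a damped pendulum equation.

\begin{proposition}\label{prop:focus}
Consider (S), or (C) with $\mu\ne1/2$. Let $v_0$ be a compactly supported law with an exit arc. Then $v_0$ is a limit of wide laws in $\VV^6$.
\end{proposition}

\begin{proof}
Let $\beta_0$ be an interior point of an exit arc $I_0$ of $v_0$. Write $k=\tau'(r)$. Fix $\beta\in\RR$ and a smooth function $\chi$ with compact support in $(0,\infty)$. Define
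\[
v_R(r)=\frac{a(r)}{k}\sin(\tau(r)-\beta),\qquad a(r)=r^{-3}\chi(r/R)\,D(k).
\]
In (S) we take $D=1$. In (C) we take $D(k)=\sum m_i\mathsf J_1(\sigma_ik)$, where $\mathsf J_1$ is the Bessel function, so that $D=\OO(k^{-1/2})$. In both cases $v_R^{(j)}=\OO(R^{-7/2+j/2})$. Hence $v_R\to0$ in $\VV^6$ as $R\to\infty$.

Consider an orbit of $v_0+v_R$ in $P^-$, and put $r=Rx$. It satisfies $dh/dr=F+\OO(r^{-4})$, where $F$ is the radial force due to $v_R$. Since $F=\OO(R^{-3})$, we have $h=\OO(R^{-2})$ on the support of $v_R$. During one revolution of $\theta$, the radius changes by $\OO(R^{-1/2})$. By \eqref{eq:phi}, $\phi$ changes by $\OO(R^{-1})$, and so do $k$ and the logarithm of $|d\theta/dr|$.

We now expand $F$, using $\tau=\phi-\theta$. In (S),
\[
F=-v_R'(r)+\frac{ak}{2r}\,\ell(\theta)^2\sin(\phi-\beta-\theta)+\OO(r^{-4}).
\]
The first term contributes only $\OO(R^{-7/2})$ to $h$. The average of the second over $\theta$ is $\frac{ak}{2r}\langle\ell^2\cos\theta\rangle\sin(\phi-\beta)$. Here $\langle\ell^2\cos\theta\rangle<0$, because $\ell$ is even and increasing on $[0,\pi]$. In (C),
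\[
F=-a\sum m_i\cos(\phi-\beta-\theta+\sigma_ik\cos\theta)+\OO(r^{-15/4}),
\]
and the average of the main term over $\theta$ is $aD(k)\sin(\phi-\beta)$.

In both cases the average has the form $\kappa(r)\,r^{-7/2}\chi(x)\sin(\phi-\beta)$, with $\kappa$ bounded. By the estimates over one revolution, replacing $F$ by this average changes $h$ by $\OO(R^{-11/4})$.

As $R\to\infty$, the functions $x\mapsto\kappa(Rx)$ converge weakly to a constant $\kappa_0\ne0$. This is clear in (S). In (C) we have $\kappa\sim\sqrt2\,kD(k)^2$ and
\[
kD(k)^2=\frac2\pi\Big(\frac{1-\mu}{\sqrt\mu}\cos\big(\mu k-\tfrac{3\pi}4\big)-\frac{\mu}{\sqrt{1-\mu}}\cos\big((1-\mu)k-\tfrac{3\pi}4\big)\Big)^2+\OO(k^{-1}).
\]
This has positive mean value, since $\mu\neq1-\mu$.

Put $y=R^{5/2}h$. By the above and \eqref{eq:phi}, the pair $(\phi,y)$ converges as $R\to\infty$ to a solution of
\[
\frac{d\phi}{dx}=\Big(\frac x2\Big)^{3/2}y,\qquad \frac{dy}{dx}=\kappa_0\,\chi(x)\,x^{-7/2}\sin(\phi-\beta).
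\]
For large $x$, this solution has $y=0$, and $\phi$ is the phase of the orbit. Choose $\beta=\beta_0$ if $\kappa_0<0$, and $\beta=\beta_0+\pi$ otherwise. In the variable $\varsigma=-\log x$, which increases along the orbit, we obtain
\[
\phi_{\varsigma\varsigma}+\tfrac52\,\phi_\varsigma+2^{-3/2}|\kappa_0|\,\chi\,\sin(\phi-\beta_0)=0 .
\]
When $\chi=1$, the solutions that start at rest with $|\phi-\beta_0|\le\pi/2$ converge uniformly to the equilibrium $\beta_0$. Choose $\chi$ close to the indicator function of a long interval of $\varsigma$. Then all these solutions have their limit $\phi(\varsigma=+\infty)$ in $I_0$.

Below the support of $v_R$ we have $h=R^{-5/2}y+\OO(r^{-3})$, with $y$ the constant final value. By \eqref{eq:phi}, the value of $\phi$ at a fixed radius $\bar r$ is $\phi(+\infty)+\OO(\bar r^{-1/2})+o(1)$.

Take any sequence of orbits of $v_0+v_R$ in $P^-$, with $R\to\infty$ and phases in $[\beta_0-\frac\pi2,\beta_0+\frac\pi2]$. We have shown that a subsequence converges to an orbit of $v_0$ in $P^-$ with phase in $I_0$. This orbit is in $H^+$. By openness, $[\beta_0-\frac\pi2,\beta_0+\frac\pi2]$ is an exit arc of $v_0+v_R$ for large $R$.
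\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:exit} and Proposition \ref{prop:focus}, wide laws are dense in a neighborhood of $0$ in $\VV^6$. Apply Proposition \ref{prop:generic}.
\end{proof}

\subsection{Newton's law is wide in the circular problem}

To first order in $\mu$, exactly half of the phases lead to ejection. The next order decides whether the law is wide. It is favorable because the energy exchanged with the primaries grows with the energy of the body.

\begin{proposition}\label{prop:newtonwide}
Consider (C) with $v=0$, $J$ large enough and $0<\mu<\mu_0(J)$. There is an exit arc of length greater than $\pi$.
\end{proposition}

The proof is given in Appendix \ref{app}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Any sequence of compactly supported laws tending to $0$ in $\VV^\infty$ is admissible for $v_0=0$. By Proposition \ref{prop:newtonwide} and Lemma \ref{lem:robust}(a), all compactly supported laws near $0$ are wide. Apply Proposition \ref{prop:generic}.
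\end{proof}

\begin{remark}
In this regime the Newtonian problem has gaps of its own. By Lemma \ref{lem:robust}(b), there are infinitely many intervals of distances, tending to infinity, such that every orbit with an apocenter in one of them belongs to $H^+\cup H^-$.
\end{remark}

\section{Newton's law: proof of Theorem \ref{thm:C}}\label{sec:newton}

In this section $v=0$. In (C) with $J$ large, the oscillatory orbits lie in the exterior component of $\MM$, where $r\ge\sqrt J$, and we restrict to it.

By \eqref{eq:escape} and reversibility, an orbit outside $H^+\cup H^-$ has $|\dot q|^2\le100/r$ whenever $r$ is large. In (C) it therefore has $\dot\theta\in[\frac12,\frac32]$ at all times. So in both models we can use $\theta$ as time along such orbits.

Let $f$ be the Poincar\'e map of the section $\theta=0$. It preserves area. Let $\KK$ be the closed invariant set of points of the section that are not in $H^+\cup H^-$. The parabolic points lie on countably many curves. By Lemma \ref{lem:schw} and reversibility,
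\begin{equation}\label{eq:null}
\text{the symmetric difference of }H^+\text{ and }H^-\text{ has measure zero.}
\end{equation}

The following lemma is in the spirit of Mather's work on invariant connected sets of area preserving maps \cite{Ma}.

\begin{lemma}\label{lem:path}
If $x$ can be joined to $f^N(x)$ by a path in $\KK$ for some $N\ge1$, then $x$ is not oscillatory.
\end{lemma}

\begin{proof}
By concatenating iterates of the path we may assume $N\ge2$. Let $I$ be an exit arc, given by Lemma \ref{lem:exit}. By Lemma \ref{lem:robust}(b), there is $R_*$ such that every apocenter with $R_a\ge R_*$ of an orbit in $\KK$ satisfies
\[
T_0(u_0(R_a))\pm\theta_a\notin I\pmod{2\pi}.
\]

Suppose that $x$ is oscillatory, and choose an apocenter of its orbit with $R_a$ very large. It is nondegenerate, so it can be continued along the path, with $\theta_a$ regarded as a real time. As long as $R_a\ge R_*$, each of the two real numbers $T_0\pm\theta_a$ varies by less than $2\pi$. The same then holds for $T_0$ and for $\theta_a$. So $R_a$ remains very large and $(R_a,\theta_a)$ remains bounded. The continuation therefore reaches the end of the path.

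At the end we have an apocenter of the orbit of $f^N(x)$. It is an apocenter of the orbit of $x$, which occurs later than the original one by a time between $2\pi(N-1)$ and $2\pi(N+1)$. This is impossible, since the original excursion lasts much longer than this and has only one apocenter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
(1) Let $U$ be a disc of the section that contains an oscillatory point $x$ and does not meet $H^+$. The open set $U\cap H^-$ has measure zero by \eqref{eq:null}, so it is empty. Thus $U\subset\KK$. Almost every point of $U$ returns infinitely often to a compact set, and is therefore recurrent. Hence $f^N(U)\cap U\neq\emptyset$ for some $N\geq1$. Then $U\cup f^N(U)$ contains a path from $x$ to $f^N(x)$, contrary to Lemma \ref{lem:path}. So $OS^+$ lies in the boundary of the open set $H^+$.

(2) In the McGehee coordinates $(\sqrt{2/r},\dot r)$, the map $f$ extends analytically to a fixed point at infinity, where its derivative is the identity \cite{McG,Mo}. Adding this point makes $\KK$ compact. Since $r$ grows at most linearly, the change of coordinates does not affect the Lyapunov exponents.

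Up to a null set, $OS^+\subset\KK$, and $f$ is conservative on $OS^+$. Split $OS^+$ into two invariant parts. The first carries a finite invariant measure equivalent to area. On the second, almost every orbit visits each set of finite area with frequency zero. On the second part, orbits spend almost all their time near infinity, where $Df$ is close to the identity. So their exponents vanish.

On the first part the exponents are $\pm\lambda$. Suppose that $\lambda>0$ on a set of positive area. Pesin's theory \cite{BP} gives a compact set $\Lambda\subset OS^+$ of positive area, whose points are recurrent and have local stable and unstable curves of uniform size. These curves are transversal, depend continuously on the point, and form absolutely continuous families.

Points of $W^u_{\rm loc}(x)$ are not in $H^-$, since their past is asymptotic to that of $x$. By \eqref{eq:null} and absolute continuity, for almost every $x\in\Lambda$, almost every point of $W^u_{\rm loc}(x)$ lies in $\KK$. As $\KK$ is closed, the whole curve lies in $\KK$. The same holds for $W^s_{\rm loc}(x)$.

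By recurrence, there are two such points $x$ and $f^N(x)$ in $\Lambda$ so close that $W^u_{\rm loc}(x)$ meets $W^s_{\rm loc}(f^N(x))$. This gives a path in $\KK$ from $x$ to $f^N(x)$, again contrary to Lemma \ref{lem:path}.
\end{proof}

\appendix
\section{The length of the exit arc in the circular problem}\label{app}

We prove Proposition \ref{prop:newtonwide}. The Melnikov potential $L$ below is well known \cite{LS,GMS}. What we need in addition is its derivative with respect to the energy. The dependence on the energy of exponents of this kind was computed in stellar dynamics by Heggie \cite{He}.

\medskip\noindent\emph{Reduction to two integrals.}
Fix $J$ large. Write $H=E+\mu W$, where $E$ is the Keplerian energy about the center of mass. Use the canonical elements $(s,E,\gamma,G)$, where $s$ is the time since pericenter and $\gamma$ is the argument of pericenter. Then $W=W(s,E,G,t-\gamma)$. With $\varphi=t-s-\gamma$, the equations are
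\[
\dot s=1+\mu W_E,\qquad \dot E=-\mu W_s,\qquad \dot\varphi=-\mu(W_E+W_G),\qquad G=J+E+\mu W .
\]
Put $\langle s\rangle=1+|s|$. On a complex domain $|E|\le\delta\langle s\rangle^{-2/3}$, the function $W$ is analytic and $\OO(\langle s\rangle^{-2})$. Moreover $W_s=\OO(\langle s\rangle^{-3})$ and $W_E+W_G=\OO(\langle s\rangle^{-4/3})$.

Take $s$ as independent variable. For small $\mu$, the integral equations on $(-\infty,0]$ with $E(-\infty)=0$ and $\varphi(-\infty)=\varphi^-$ are solved by contraction. The solution is analytic in $(\mu,\varphi^-)$ and has $E=\OO(\mu\langle s\rangle^{-2})$. It is the orbit in $P^-$ whose phase is $\varphi^-$ plus a fixed constant.

At $s=0$ these orbits form a graph $E=e(\varphi)$. By reversibility, the outgoing parabolic orbits form the graph $E=e(-\varphi)$. Define
\[
L(\varphi)=\int_\RR W\,ds,\qquad M(\varphi)=\int_\RR(W_E+W_G)\,ds,
\]
where the integrands are evaluated at $(s,0,J,s+\varphi)$ and $\mu=0$. Then, in the $C^1$ sense,
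\[
e(\varphi)-e(-\varphi)=\mu L'(\varphi)+\OO(\mu^2).
\]
The left side vanishes exactly at $\varphi=0$ and $\varphi=\pi$. At these two points the integrand of $M$ is even in $s$, so
\begin{equation}\label{eq:shift}
\varphi^-=\varphi+\tfrac\mu2M(\varphi)+\OO(\mu^2)\qquad(\varphi=0,\pi).
\end{equation}
The region $e(-\varphi)<E\le\delta$ of the section $s=0$ is connected. None of its orbits is parabolic on the way out, and those with $E=\delta$ are hyperbolic. So the whole region is in $H^+$.

Write $L=L_0+2\sum_{n\ge1} L_n\cos n\varphi$, and similarly for $M$. We show below that, as $J\to\infty$,
\begin{equation}\label{eq:mel}
L_1\sim-\frac{\sqrt{2\pi}}8J^{-1/2}e^{-J^3/3},\qquad M_1\sim\frac25J^5L_1,\qquad \sum_{n\ge2}n^2(|L_n|+|M_n|)=o(|L_1|).
\end{equation}
It follows that for $J$ large and $\mu$ small, $e(\varphi)>e(-\varphi)$ on $(0,\pi)$. These incoming orbits are therefore in $H^+$. By \eqref{eq:shift}, their phases fill an open arc of length
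\[
\pi+\tfrac\mu2\big(M(\pi)-M(0)\big)+\OO(\mu^2)=\pi+2\mu|M_1|(1+o(1))+\OO(\mu^2),
\]
which exceeds $\pi$ for small $\mu$. This proves the proposition.

\medskip\noindent\emph{Proof of \eqref{eq:mel}.}
For $\mu=0$, with $c_j=\binom{2j}j4^{-j}$,
\[
W=\frac1r+\frac{\mathrm{Re}(\bar qe^{it})}{r^3}-\frac1{|q-e^{it}|}=-\frac1r\sum_{j+k\ge2}c_jc_k\Big(\frac{e^{it}}q\Big)^j\Big(\frac{e^{-it}}{\bar q}\Big)^k .
\]
Put $\hat E=G^2E$. A Keplerian orbit is given by $q=e^{i\gamma}G^2\alpha_+^2$, $\bar q=e^{-i\gamma}G^2\alpha_-^2$ and $ds=G\,r\,dz$, where
\[
\alpha_\pm=\sqrt{q_0}\cosh\lambda z\pm\frac{i\sinh\lambda z}{2\lambda\sqrt{q_0}},\qquad \lambda^2=\frac{\hat E}2,\qquad q_0=\frac1{1+\sqrt{1+2\hat E}} .
\]
At $E=0$ we have $\alpha_\pm=(1\pm iz)/\sqrt2$. Expanding in $\hat E$,
\[
s=G^3\Big(\frac z2+\frac{z^3}6+\hat E\,\Pi(z)+\OO(\hat E^2)\Big),\qquad \Pi(z)=-\frac z4+\frac{z^3}6+\frac{z^5}{60}.
\]
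Note that $i\,\Pi(i)=2/5$. For $n\ge1$ we obtain
\[
L_n=-\sum_{k\geq0,\ 2k+n\ge2}c_kc_{k+n}\,G^{1-4k-2n}\int e^{ins}\alpha_+^{-2k-2n}\alpha_-^{-2k}\,dz,
\]
evaluated at $E=0$ and $G=J$.

Move the path of integration to $z=i+J^{-3/2}x$ with $\mathrm{Im}\,x=-1$. On this line
\[
|e^{ins}|\le e^{-nJ^3/3+n/2-n(\mathrm{Re}\,x)^2/4},\qquad |\alpha_+|\ge J^{-3/2}/\sqrt2,\qquad |\alpha_-|\ge1 .
\]
So the term $(k,n)$ is at most $C^{k+n}J^{n-k-1/2}e^{-nJ^3/3}$. The term $k=n=1$ dominates all the others together. By dominated convergence, it is asymptotic to
\[
-2c_1c_2\,J^{-1/2}e^{-J^3/3}\int_{\mathrm{Im}\,x=-1}x^{-4}e^{-x^2/2}\,dx=-\frac{\sqrt{2\pi}}8J^{-1/2}e^{-J^3/3}.
\]

For $M_n$ we shift the path in the same way. On the new path the integrands decay like Gaussians. So we may apply $\partial_E+\partial_G$ at fixed $z$ instead of fixed $s$, since the difference is an exact derivative. This multiplies the integrand of the term $(k,n)$ by
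\[
J^5\Big(in\,\Pi(z)+\OO\big((k+n)J^{-3/2}(1+|z|)^3\big)\Big).
\]
The same bounds apply, and the term $k=n=1$ dominates again. As $i\,\Pi(i)=2/5$, we get $M_1\sim\frac25J^5L_1$. This completes the proof of \eqref{eq:mel}. \qed

\end{document}
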